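\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Imaginary}{Im}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\RInd}{R-Ind}

\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
\newcommand{\lv}{\lvert}
\newcommand{\rv}{\rvert}
\newcommand{\lV}{\lVert}
\newcommand{\rV}{\rVert}
\newcommand{\db}{\bar\partial}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
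\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The CR Paneitz Operator and Stein Fillings]{The CR Paneitz Operator and the Topology of Stein Fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Betti number $b_2^+$ of a two-dimensional Stein domain is the largest number of positive eigenvalues of the CR Paneitz operator of its boundary which can tend to zero under perturbations of the CR structure. We also prove an explicit upper bound for $b_2^+$ in terms of the Webster curvature, the torsion and a Sobolev constant of the boundary. Both results come from a Hodge index theorem for the linking form of the contact structure, and both extend to singular Stein fillings. As applications, we bound $b_2^+$ by the total $Q^\prime$-curvature and the CR Yamabe constant when the latter is positive, and we bound Epstein's relative index without any smallness assumption.
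\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

This paper concerns two questions about a CR three-manifold which bounds a complex surface. How does the spectrum of its CR Paneitz operator react to a perturbation of the CR structure? How much topology can the surface have, given the curvature of its boundary? One index theorem gives answers to both.

Our conventions are those of Lee~\cite{Lee1988}. Let $M$ be a closed connected three-manifold with contact form $\theta$, oriented by $dV=\theta\wedge d\theta$, and let $\xi=\ker\theta$. A smooth complex structure $J$ on $\xi$ is \emph{compatible} with $\theta$ if its Levi form is positive. We use local coframes $\{\theta,\theta^1,\theta^{\bar1}\}$, dual to $\{T,Z_1,Z_{\bar1}\}$, in which
\begin{equation}
\label{eqn:structure}
d\theta=i\theta^1\wedge\theta^{\bar1},\qquad d\theta^1=\theta^1\wedge\theta_1{}^1+A_{\bar1\bar1}\,\theta\wedge\theta^{\bar1},
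\end{equation}
and $d\theta_1{}^1\equiv R\,\theta^1\wedge\theta^{\bar1}$ modulo $\theta$. Here $R$ is the Webster curvature and $A_{11}$ is the torsion, and we set $\lv A\rv=\lv A_{11}\rv$. Subscripts denote covariant derivatives. Functions $u$ and $(1,0)$-forms $\sigma_1\theta^1$ satisfy
\begin{equation}
\label{eqn:commute}
u_{1\bar1}-u_{\bar11}=iu_0,\quad u_{01}-u_{10}=A_{11}u_{\bar1},\quad \sigma_{1,1\bar1}-\sigma_{1,\bar11}=i\sigma_{1,0}+R\sigma_1 .
\end{equation}
We write $\lp\cdot,\cdot\rp$ and $\lV\cdot\rV_p$ for the $L^2$ inner product and the $L^p$ norms of $dV$. With $\lv\nabla_bu\rv^2=\lv u_1\rv^2+\lv u_{\bar1}\rv^2$, the CR Yamabe constant is
\[ Y[J]=\inf_{u\neq0}\ \lV u\rV_4^{-2}\int_M\left(4\lv\nabla_bu\rv^2+Ru^2\right)dV . \]

Set
\[ P_3u=\left(u_{\bar111}+iA_{11}u_{\bar1}\right)\theta^1,\qquad P_4u=(P_3u)_{1,\bar1}. \]
The real functions annihilated by $P_3$ form the space $\mP$ of CR pluriharmonic functions~\cite{Lee1988}. The operator $P_4$ is the CR Paneitz operator of Graham and Lee~\cite{GrahamLee1988}; it is real and symmetric. The \emph{supplementary space} is
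\[ W^J=\left(\ker P_4\cap C^\infty(M;\bR)\right)/\mP . \]
For every compatible $J$, the operator $P_4$ is essentially self-adjoint, and its nonzero spectrum consists of isolated eigenvalues of finite multiplicity with smooth eigenfunctions~\cite[Theorems~1.1 and~1.2]{Takeuchi2024}. We denote by $n(J,\varepsilon)$ the number of eigenvalues in the open interval $(0,\varepsilon)$, counted with multiplicity.

\begin{defn}
A \emph{filling} of $(M,J)$ is a compact connected domain $X$ in a K\"ahler surface whose boundary is smooth, strictly pseudoconvex and CR equivalent to $(M,J)$.
\end{defn}

Stein domains are fillings of their boundaries. A filling exists exactly when $(M,J)$ is embeddable in some $\bC^N$~\cite[Theorem~8.1]{Lempert1995}, and it is then a resolution of the normal Stein space bounded by $M$.

Chanillo, Chiu and Yang~\cite{ChanilloChiuYang2012} proved that $P_4\geq0$ and $Y[J]>0$ together imply embeddability. In the other direction, Case, Chanillo and Yang~\cite{CaseChanilloYang2016} showed that the properties $P_4\geq0$ and $W^J=0$ persist along certain real analytic families of embeddable structures. Their hypotheses include uniformly positive Webster curvature and the stability of the CR pluriharmonic functions. Takeuchi~\cite{Takeuchi2020} then established both properties for every embeddable structure. This does not describe what happens under deformation, since zero is an eigenvalue of infinite multiplicity and arbitrarily close structures need not be embeddable. Negative eigenvalues can appear~\cite{ChanilloChiuYang2012,Takeuchi2024}. For the supplementary space of deformed or non-embeddable structures, see~\cite{CaseChanilloYang2015,HoTakeuchi2026}.

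Our second question goes back to Epstein's relative index $\RInd(J_0,J_1)$, which compares the spaces of CR functions of two embeddable structures on $(M,\xi)$~\cite{Epstein1998}. Epstein computed it in terms of fillings~\cite{Epstein2008} and proved that it is bounded among sufficiently small embeddable deformations~\cite{Epstein2012}. As he observed there, a global bound amounts to a bound for $b_2^++b_2^0+\dim H^{0,1}$ over all fillings. For Stein fillings such a bound had been conjectured by Ozbagci and Stipsicz. However, Baykur and Van Horn-Morris~\cite{BaykurVanHornMorris2015} found contact manifolds with arbitrarily large Stein fillings, so a global bound must involve the geometry of $J$.

Two numbers enter our statements. Let $b_2^+(X)$, $b_2^-(X)$ and $b_2^0(X)$ be the positive index, negative index and nullity of the intersection form of $X$. Let $H^{0,1}(X)$ be the Dolbeault group of forms smooth up to the boundary. Its complex dimension $h^{0,1}(X)$ is finite, and is zero when $X$ is Stein~\cite{FollandKohn1972}.

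\begin{defn}
Let $X$ be a filling, and let $r(X)$ be the real rank of the natural map $H^1(X;\bR)\to H^{0,1}(X)$. Set
\begin{align*}
\kappa(X)&=b_2^+(X)+2h^{0,1}(X)-r(X),\\
g(X)&=b_2^+(X)+b_2^0(X)+2h^{0,1}(X).
\end{align*}
\end{defn}

Thus $b_2^+\leq\kappa\leq g$, and $\kappa=b_2^+$ for a Stein domain. Our first theorem identifies $\kappa$ as the exact measure of the instability of the positive spectrum.

\begin{thm}
\label{thm:spectrum}
Let $X$ be a filling of $(M,J)$. There are constants $\varepsilon,\delta>0$ with the following properties.
\begin{enumerate}
\item If $J'$ is compatible with $\theta$ and $\lV J'-J\rV_{C^1}<\delta$, then
\[ \dim W^{J'}+n(J',\varepsilon)\leq\kappa(X). \]
\item If in addition $(M,J')$ has a filling $X'$, then $n(J',\varepsilon)=\kappa(X)-\kappa(X')$.
\item There are compatible structures $J_k\to J$ in $C^\infty$ and positive numbers $\varepsilon_k\to0$ such that $n(J_k,\varepsilon_k)=\kappa(X)$.
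\end{enumerate}
In particular, if $X$ is a Stein domain, then
\[ b_2^+(X)=\lim_{\tau\to0^+}\ \limsup_{J'\to J}\ n(J',\tau). \]
\end{thm}

\begin{remark}
If $X\subset\bC^2$, then $\kappa(X)=0$. Hence for every $J'$ which is $C^1$-close to $J$, embeddable or not, the smooth kernel of $P_4$ consists of the CR pluriharmonic functions and there is no eigenvalue in $(0,\varepsilon)$.
\end{remark}

Our second theorem bounds $g$ by the curvature of the boundary. Let $\mF$ be the space of smooth $(1,0)$-forms $\sigma=\sigma_1\theta^1$ with $\sigma_{1,\bar1}=0$, and put
\[ \mI(\sigma)=\int_M\left(\lv\sigma_{1,1}\rv^2+R\lv\sigma_1\rv^2+\Imaginary\left(A_{11}\sigma_{\bar1}^2\right)\right)dV, \]
where $\sigma_{\bar1}=\overline{\sigma_1}$. Let $N(\theta)$ be the largest dimension of a real subspace of $\mF$ on which $\mI\leq0$.

\begin{thm}
\label{thm:curvature}
Let $X$ be a filling of $(M,J)$. Then $g(X)\leq N(\theta)$, and equality holds if $\theta$ is torsion-free. Moreover, suppose that $q\in C^\infty(M;\bR)$ and $S>0$ satisfy
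\begin{equation}
\label{eqn:sobolev}
S\lV u\rV_4^2\leq\int_M\left(\lv\nabla_bu\rv^2+qu^2\right)dV\quad\text{for all } u\in C^\infty(M;\bR).
\end{equation}
Then
\begin{equation}
\label{eqn:main_bound}
b_2^+(X)+b_2^0(X)+2h^{0,1}(X)\leq\frac{2e^2}{S^2}\int_M\left(q+\lv A\rv-R\right)_+^2dV .
\end{equation}
In particular, if $Y[J]>0$, then for every contact form,
\begin{equation}
\label{eqn:yamabe_bound}
b_2^+(X)+b_2^0(X)+2h^{0,1}(X)\leq\frac{32e^2}{Y[J]^2}\int_M\left(\lv A\rv-\tfrac34R\right)_+^2dV .
\end{equation}
\end{thm}

\begin{remark}
By the Folland--Stein inequality, \eqref{eqn:sobolev} holds with $q=1$ and some $S>0$. Thus~\eqref{eqn:main_bound} applies to every embeddable structure. Its linear growth in the curvature integral is optimal (Remark~\ref{rem:sharp}), but we do not claim that the constant $2e^2$ is.
\end{remark}

Both theorems rest on a comparison of $P_4$ with a quadratic form which does not involve $J$. Let $\Omega$ be the space of smooth real sections of $\xi^\ast$. Each $\alpha\in\Omega$ has a unique extension to a one-form $\tilde\alpha$ with $\theta\wedge d\tilde\alpha=0$. Rumin's operator~\cite{Rumin1994} is $D\alpha=d\tilde\alpha$, and the \emph{linking form} is the symmetric form
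\[ \mL(\alpha,\alpha')=-\int_M\tilde\alpha\wedge D\alpha' . \]
Its radical is $\mK=\ker D$. Set $d_bu=du|_\xi$ and $d^c_Ju=-d_bu\circ J$, and let
\[ \mV=\left\{d_bv+d_J^cu\colon u,v\in C^\infty(M;\bR)\right\}. \]
Since $\mL(d_J^cu,d_J^cu)=4\lp P_4u,u\rp$, Takeuchi's theorem says that $\mL\geq0$ on $\mV$. We determine how far $\mV$ is from being maximal with this property. The symbol $\perp$ refers to $\mL$.

\begin{thm}
\label{thm:index}
Let $X$ be a filling of $(M,J)$. There is a subspace $\mU\subset\Omega$ containing $\mV+\mK$ with the following properties.
\begin{enumerate}
\item $\dim\mU/\mV=g(X)$ and $\dim\mU/(\mV+\mK)=\kappa(X)$.
\item $\mL(\alpha,\alpha)>0$ for $\alpha\in\mU\setminus\mK$, and $\mL(\alpha,\alpha)<0$ for $\alpha\in\mU^\perp\setminus\mK$.
\item $\Omega=\mU+\mU^\perp$.
\item If $\mU'\supset\mV$ is a subspace on which $\mL\geq0$, then $\dim\mU'/\mV\leq g(X)$.
\end{enumerate}
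\end{thm}

The positivity in (2) extends the Siu--Sampson type argument of~\cite{Takeuchi2020} from the forms $dd^cu$ to all closed $(1,1)$-forms. The eigenvalue count behind~\eqref{eqn:main_bound} is the heat kernel argument of Li and Yau~\cite{LiYau1983}; see also~\cite{FrankLiebSeiringer2010}.

We close with three applications. Let $\mE[J]$ be the infimum of the right side of~\eqref{eqn:main_bound} over all contact forms for $\xi$ and all pairs $(q,S)$ satisfying~\eqref{eqn:sobolev}. It is a finite CR invariant. The total $Q^\prime$-curvature of an embeddable structure is
\[ \overline{Q}{}^\prime[J]=\int_M\left(R^2-4\lv A\rv^2\right)dV, \]
computed in any contact form of zero CR $Q$-curvature, such as a pseudo-Einstein form~\cite{CaseYang2013,Takeuchi2020}. It equals $16\pi^2$ on the standard sphere.

\begin{cor}
\label{cor:applications}
Let $X$ be a filling of $(M,J)$.
\begin{enumerate}
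\item If $Y[J]>0$, then
\[ b_2^+(X)+b_2^0(X)+2h^{0,1}(X)\leq8e^2\left(1-\frac{\overline{Q}{}^\prime[J]}{Y[J]^2}\right). \]
\item If $J'$ is any other embeddable structure compatible with $\theta$, then
\[ \lv\RInd(J,J')\rv\leq\tfrac12\max\left\{\mE[J],\mE[J']\right\}. \]
\item If $X$ is Stein, then $b_1(X)+b_2(X)\leq6\,\mE[J]+C$, where $C$ depends only on the contact manifold $(M,\xi)$.
\end{enumerate}
\end{cor}

\section{The proof of Theorem~\ref{thm:index}}
\label{sec:index}

We construct $\mU$ from the boundary values of closed $(1,1)$-forms on $X$. The following known facts are needed.
\begin{enumerate}
\item[(a)] $X$ has the homotopy type of a two-dimensional complex, being diffeomorphic to a blow-up of a Stein domain~\cite{BogomolovDeOliveira1997}. Hence $H^1(X,M;\bR)=0$.
\item[(b)] Every $(0,2)$-form on a connected noncompact complex surface is $\db$-exact~\cite{Siu1969}. This applies to a neighborhood of $X$.
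\item[(c)] Let $\omega=f\,\theta\wedge\theta^1$ be a smooth closed form on $M$. If $\int_M\omega\wedge\sigma=0$ for all smooth $\db$-closed $(0,1)$-forms $\sigma$ on $X$, then $\omega$ is the restriction of a holomorphic two-form on $X$, smooth up to the boundary~\cite{KohnRossi1965}, \cite[Section~5.3]{FollandKohn1972}.
\item[(d)] Since $(M,J)$ is embeddable, $P_4$ has closed range. The orthogonal projection $\Pi$ onto its kernel and its partial inverse $G$ are Heisenberg pseudodifferential operators of orders $0$ and $-4$~\cite{Hsiao2015,Takeuchi2023,Takeuchi2024}. In particular, both preserve smoothness.
\end{enumerate}

We first express $D$ and $\mL$ in a coframe. The relation with $P_4$ appears in~\cite{Takeuchi2020}.

\begin{lem}
\label{lem:formulas}
Let $J$ be any compatible structure. If $\alpha=\alpha_1\theta^1+\alpha_{\bar1}\theta^{\bar1}\in\Omega$, then $\tilde\alpha=\alpha+t\theta$ with $t=i(\alpha_{\bar1,1}-\alpha_{1,\bar1})$, and
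\begin{equation}
\label{eqn:D}
D\alpha=\theta\wedge\left(\gamma_1\theta^1+\gamma_{\bar1}\theta^{\bar1}\right),\qquad\gamma_1=\alpha_{1,0}+A_{11}\alpha_{\bar1}-t_1 .
\end{equation}
For every $\alpha'\in\Omega$,
\begin{equation}
\label{eqn:L}
\mL(\alpha',\alpha)=-2\Imaginary\int_M\alpha'_{\bar1}\gamma_1\,dV .
\end{equation}
If $\alpha=d_J^cu$, then $\gamma_1\theta^1=2P_3u$.
\end{lem}

\begin{proof}
By~\eqref{eqn:structure},
\[ d\alpha=-t\,d\theta+2\Real\left((\alpha_{1,0}+A_{11}\alpha_{\bar1})\,\theta\wedge\theta^1\right). \]
This gives the formulas for $\tilde\alpha$ and $D\alpha$. Wedging with $\alpha'$ gives~\eqref{eqn:L}. For $\alpha=d_J^cu$ we have $\alpha_1=-iu_1$ and $t=-u_{1\bar1}-u_{\bar11}$. By~\eqref{eqn:commute},
\[ \gamma_1=-iu_{10}+iA_{11}u_{\bar1}+2u_{\bar111}+iu_{01}=2\left(u_{\bar111}+iA_{11}u_{\bar1}\right). \qedhere \]
\end{proof}

The form $\mL$ descends to $\mB=D\Omega\cong\Omega/\mK$, where we denote it by the same letter. For $\beta=D\alpha$ as in~\eqref{eqn:D}, define $\delta_J\beta=\frac12\Real\gamma_{1,\bar1}$. Lemma~\ref{lem:formulas} and integration by parts give
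\begin{equation}
\label{eqn:delta}
\mL(Dd_J^cv,\beta)=4\lp v,\delta_J\beta\rp,\qquad\delta_JDd_J^cu=P_4u .
\end{equation}
The equation $d\beta=0$ says that $\Imaginary\gamma_{1,\bar1}=0$. Therefore $\delta_J\beta=0$ exactly when the form $\omega=2\gamma_1\,\theta\wedge\theta^1$ is closed. Note that $\beta=\Real\omega$.

We now pass to the filling, on which we put $d^c=i(\db-\partial)$. Let $\eta$ be a smooth closed real two-form on $X$, and let $a$ be a real one-form on $M$ with $da=\eta|_M$. For any extension $\hat a$ of $a$, the form $\eta-d\hat a$ defines a class $[\eta,a]\in H^2(X,M;\bR)$ which is independent of the extension. By Stokes' theorem, the intersection form is
\begin{equation}
\label{eqn:intersection}
[\eta,a]\cdot[\eta',a']=\int_X\eta\wedge\eta'-\int_Ma\wedge da' .
\end{equation}
Its radical is the image of $H^1(M;\bR)$, that is, the set of classes $[0,a]$.

Let $\mZ$ be the space of all such pairs $(\eta,a)$ with $\eta$ of type $(1,1)$. It has subspaces $\mZ_0\subset\mZ_1$ given by
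\begin{align*}
\mZ_1&=\left\{(d\zeta,\zeta|_M)\colon\zeta\text{ is a real one-form on $X$ with }\db\zeta^{0,1}=0\right\},\\
\mZ_0&=\left\{(d\zeta,\zeta|_M)\colon\zeta=dv+d^cu\text{ for some }u,v\in C^\infty(X;\bR)\right\}.
\end{align*}

\begin{lem}
\label{lem:exact}
The maps $(\eta,a)\mapsto[\eta,a]$ and $(d\zeta,\zeta|_M)\mapsto[\zeta^{0,1}]$ induce isomorphisms
\[ \mZ/\mZ_1\cong H^2(X,M;\bR),\qquad\mZ_1/\mZ_0\cong H^{0,1}(X). \]
\end{lem}

\begin{proof}
Represent a relative class by a closed form $\eta$ supported in the interior of $X$. By (b), there is a real one-form $\zeta$ with $\db\zeta^{0,1}=\eta^{0,2}$. Then $(\eta-d\zeta,-\zeta|_M)$ lies in $\mZ$ and represents the given class. Also, $[\eta,a]=0$ exactly when $(\eta,a)=(d\zeta,\zeta|_M)$ for some $\zeta$, and $d\zeta$ has type $(1,1)$ exactly when $\db\zeta^{0,1}=0$. This proves the first isomorphism.

If $d\zeta=0$ and $\zeta|_M=0$, then $\zeta$ is exact by (a). So the second map is well defined, and it is clearly onto. Its kernel is $\mZ_0$, because $(dv+d^cu)^{0,1}=\db(v+iu)$.
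\end{proof}

The next identity is the source of all positivity in this paper. Fix a K\"ahler metric on $X$.

\begin{lem}
\label{lem:identity}
Let $(\eta,a)\in\mZ$ and $\alpha=a|_\xi$. There are a primitive $(1,1)$-form $\eta_0$ and a function $f$ on $M$ such that $(\eta_0,\tilde\alpha+f\theta)\in(\eta,a)+\mZ_0$ and
\begin{equation}
\label{eqn:identity}
\mL(\alpha,\alpha)=[\eta,a]^2+\int_X\lv\eta_0\rv^2+\int_Mf^2\,dV .
\end{equation}
\end{lem}

\begin{proof}
By solving a Dirichlet problem for the Laplacian, we find $u\in C^\infty(X;\bR)$ with $u|_M=0$ such that $\eta_0=\eta+dd^cu$ is primitive. Since $u|_M=0$, the form $d^cu$ vanishes on $\xi$. Thus $a_0=a+d^cu|_M$ equals $\tilde\alpha+f\theta$ for some $f$.

A primitive real $(1,1)$-form on a K\"ahler surface is anti-self-dual. So~\eqref{eqn:intersection} gives
\[ [\eta,a]^2=[\eta_0,a_0]^2=-\int_X\lv\eta_0\rv^2-\int_Ma_0\wedge da_0 . \]
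Since $\theta\wedge d\tilde\alpha=0$, we have $\int_Ma_0\wedge da_0=-\mL(\alpha,\alpha)+\int_Mf^2\,dV$.
\end{proof}

Let $\mC\subset H^2(X,M;\bR)$ be the sum of the radical and a maximal positive definite subspace. Thus $\dim\mC=b_2^++b_2^0$, and $c^2\geq0$ for $c\in\mC$. Let $\mZ_{\mC}$ be the preimage of $\mC$ in $\mZ$, and define
\[ \mU=\left\{a|_\xi\colon(\eta,a)\in\mZ_{\mC}\right\}. \]
The image of $\mZ_0$ in $\Omega$ is $\mV$, and the image of the pairs $(0,a)$ is $\mK$. Hence $\mV+\mK\subset\mU$.

\begin{prop}
\label{prop:positive}
The space $\mU$ satisfies Theorem~\ref{thm:index}(1), and $\mL(\alpha,\alpha)>0$ for $\alpha\in\mU\setminus\mK$.
\end{prop}

\begin{proof}
For $(\eta,a)\in\mZ_{\mC}$, all three terms on the right of~\eqref{eqn:identity} are nonnegative. If their sum is zero, then $\eta_0=0$ and $f=0$, so $D\alpha=\eta_0|_M=0$. This proves the positivity.

We claim that the kernel of $\mZ_{\mC}\to\mU/\mV$ is $\mZ_0$. Suppose that $a|_\xi\in\mV$. After subtracting an element of $\mZ_0$, we may assume that $\alpha=a|_\xi=0$. Then~\eqref{eqn:identity} gives $\eta_0=0$ and $f=0$. Hence $(\eta_0,\tilde\alpha+f\theta)=0$, and $(\eta,a)\in\mZ_0$ as claimed. By Lemma~\ref{lem:exact},
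\[ \dim\mU/\mV=\dim\mC+2h^{0,1}(X)=g(X). \]

Under the isomorphism $\mU/\mV\cong\mZ_{\mC}/\mZ_0$, the subspace $(\mV+\mK)/\mV$ corresponds to the classes of the pairs $(0,a)$. These map onto the radical of $H^2(X,M;\bR)$. Those in $\mZ_1$ are the pairs $(0,\zeta|_M)$ with $\zeta$ closed, and they form a subspace of dimension $r(X)$ in $\mZ_1/\mZ_0$. Thus $\dim(\mV+\mK)/\mV=b_2^0(X)+r(X)$, and so $\dim\mU/(\mV+\mK)=\kappa(X)$.
\end{proof}

\begin{prop}
\label{prop:negative}
If $\alpha\in\mU^\perp\setminus\mK$, then $\mL(\alpha,\alpha)<0$.
\end{prop}

\begin{proof}
Since $\alpha\perp\mV$, equation~\eqref{eqn:delta} gives $\delta_JD\alpha=0$. So $D\alpha=\Real\omega$, where $\omega$ is a nonzero closed multiple of $\theta\wedge\theta^1$.

Let $\sigma$ be a $\db$-closed $(0,1)$-form on $X$. Then $(\sigma+\bar\sigma)|_\xi\in\mU$, and $\omega\wedge\bar\sigma$ vanishes on $M$. Hence $\Real\int_M\omega\wedge\sigma=0$. The same holds for $i\sigma$. By (c), $\omega$ extends holomorphically to $X$.

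Put $c=[\Real\omega,\tilde\alpha]$. If $(\eta,a)\in\mZ_{\mC}$, then $\eta\wedge\omega=0$ for reasons of type, and so
\[ [\eta,a]\cdot c=-\int_Ma\wedge D\alpha=\mL(a|_\xi,\alpha)=0 . \]
Thus $c$ is orthogonal to a maximal positive definite subspace, whence $c^2\leq0$. By~\eqref{eqn:intersection},
\[ \mL(\alpha,\alpha)=c^2-\frac12\int_X\omega\wedge\bar\omega<0 . \qedhere \]
\end{proof}

Set $\mB_V=D\mV=\{Dd_J^cu\}$ and $\mB_-=D(\mU^\perp)$, and let $\mB_0$ be the $\mL$-orthogonal complement of $\mB_V$ in $D\mU$.

\begin{prop}
\label{prop:splitting}
There is an $\mL$-orthogonal decomposition
\begin{equation}
\label{eqn:splitting}
\mB=\mB_V\oplus\mB_0\oplus\mB_- .
\end{equation}
The form $\mL$ is positive definite on $\mB_V\oplus\mB_0$ and negative definite on $\mB_-$. Moreover, $\dim\mB_0=\kappa(X)$, the operator $\delta_J$ vanishes on $\mB_0\oplus\mB_-$, and the first component of $\beta\in\mB$ is $\beta_V=Dd_J^cG\delta_J\beta$.
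\end{prop}

\begin{proof}
Let $\beta\in\mB$. The smooth function $v=\Pi\delta_J\beta$ satisfies $P_4v=0$, so $Dd_J^cv=0$ by~\eqref{eqn:delta} and Proposition~\ref{prop:positive}. Then $4\lV v\rV_2^2=4\lp v,\delta_J\beta\rp=\mL(Dd_J^cv,\beta)=0$. Thus $u=G\delta_J\beta$ solves $P_4u=\delta_J\beta$, and $\beta-Dd_J^cu$ lies in $\ker\delta_J=\mB_V^\perp$.

Applied to $\beta\in D\mU$, this shows that $D\mU=\mB_V\oplus\mB_0$, whence $\dim\mB_0=\kappa(X)$. For general $\beta$, we also subtract the projection onto the finite-dimensional positive definite space $\mB_0$. The remainder is orthogonal to $D\mU$, so it lies in $\mB_-$. The signs are given by Propositions~\ref{prop:positive} and~\ref{prop:negative}.
\end{proof}

It remains to prove Theorem~\ref{thm:index}(4). We may assume that $\mK\subset\mU'$. Since $D\mU'$ contains $\mB_V$ and meets $\mB_-$ only in zero, the projection $D\mU'/\mB_V\to\mB_0$ is injective. Hence $\dim\mU'/(\mV+\mK)\leq\kappa(X)$, which by part (1) is equivalent to $\dim\mU'/\mV\leq g(X)$. This completes the proof of Theorem~\ref{thm:index}.

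\section{The proof of Theorem~\ref{thm:spectrum}}
\label{sec:spectrum}

The space $\mB$ and the form $\mL$ do not depend on the CR structure. We can therefore use the decomposition~\eqref{eqn:splitting} for $J$ to study the Paneitz operator $P_4'$ of a nearby structure $J'$. The identities~\eqref{eqn:delta} hold for $J'$ whether or not it is embeddable.

Write $\lV\cdot\rV_{(k)}$ for the norm of the Folland--Stein space $S^{k,2}$ of $(J,\theta)$, $k\in\bZ$. A Heisenberg pseudodifferential operator of order $m$ maps $S^{k,2}$ continuously to $S^{k-m,2}$, and $S^{-k,2}$ is dual to $S^{k,2}$~\cite{Ponge2008}. For $\beta\in\mB$ we abbreviate $\lV\beta\rV=\lV\beta\rV_{(-1)}$. The constants in this section depend on $(X,J,\theta)$ but not on $J'$.

\begin{lem}
\label{lem:bounded}
There is a constant $C$ such that, for all $\beta\in\mB$,
\[ C^{-1}\lV\beta\rV\leq\sup_{0\neq\beta'\in\mB}\frac{\lv\mL(\beta,\beta')\rv}{\lV\beta'\rV}\leq C\lV\beta\rV . \]
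\end{lem}

\begin{proof}
The wedge product pairs $\Omega$ with $\theta\wedge\Omega$ nondegenerately at each point. So $\lV\beta\rV$ is comparable to $\sup_\alpha\lv\int_M\tilde\alpha\wedge\beta\rv/\lV\alpha\rV_{(1)}$. Since $D$ has order two, $\lV D\alpha\rV\leq C\lV\alpha\rV_{(1)}$. This gives the first inequality.

Rumin's Laplacian $(d_bd_b^\ast)^2+D^\ast D$ on $\Omega$ has a partial inverse $G_\Omega$ of order $-4$ in the Heisenberg calculus~\cite{Rumin1994,Ponge2008}. For $\beta'\in\mB$, the form $\alpha'=G_\Omega D^\ast\beta'$ satisfies $D\alpha'=\beta'$ and $\lV\alpha'\rV_{(1)}\leq C\lV\beta'\rV$. This gives the second inequality.
\end{proof}

\begin{prop}
\label{prop:estimate}
There are constants $c_1,C_1,\delta>0$ such that, if $\lV J'-J\rV_{C^1}<\delta$ and $\beta\in\mB$ is $\mL$-orthogonal to $\mB_0$, then
\begin{equation}
\label{eqn:estimate}
\mL(\beta,\beta)\leq-c_1\lV\beta\rV^2+C_1\lV\delta_{J'}\beta\rV_2^2 .
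\end{equation}
\end{prop}

\begin{proof}
By (d) and Proposition~\ref{prop:splitting}, every $\beta\in\mB$ satisfies
\begin{equation}
\label{eqn:V_part}
\lV\beta_V\rV\leq C\lV G\delta_J\beta\rV_{(2)}\leq C\lV\delta_J\beta\rV_{(-2)}\leq C\lV\beta\rV .
\end{equation}
The projection onto $\mB_0$ is bounded by Lemma~\ref{lem:bounded}. Hence so is the projection $\beta\mapsto\beta_-$ onto $\mB_-$.

Let $\beta\in\mB_-$ and $\beta'\in\mB$. The Cauchy--Schwarz inequality for $-\mL$ on $\mB_-$ gives
\[ \lv\mL(\beta,\beta')\rv=\lv\mL(\beta,\beta'_-)\rv\leq\lv\mL(\beta,\beta)\rv^{1/2}\lv\mL(\beta'_-,\beta'_-)\rv^{1/2}\leq C\lv\mL(\beta,\beta)\rv^{1/2}\lV\beta'\rV . \]
By Lemma~\ref{lem:bounded}, there is a $c>0$ such that $\mL(\beta,\beta)\leq-c\lV\beta\rV^2$ on $\mB_-$.

Now let $\beta\perp\mB_0$, so that $\beta=\beta_V+\beta_-$. Using~\eqref{eqn:V_part}, we obtain
\begin{equation}
\label{eqn:unperturbed}
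\mL(\beta,\beta)\leq C\lV\beta_V\rV^2-c\lV\beta_-\rV^2\leq-\frac c2\lV\beta\rV^2+C\lV\delta_J\beta\rV_{(-2)}^2 .
\end{equation}
Finally, $\lV(d_{J'}^c-d_J^c)v\rV_{(1)}\leq C\lV J'-J\rV_{C^1}\lV v\rV_{(2)}$. By~\eqref{eqn:delta} and duality,
\[ \lV(\delta_{J'}-\delta_J)\beta\rV_{(-2)}\leq C\lV J'-J\rV_{C^1}\lV\beta\rV . \]
For small $\delta$ this error is absorbed by the negative term in~\eqref{eqn:unperturbed}.
\end{proof}

From now on we fix $\varepsilon=4/C_1$. When $J'$ has a filling $X'$, we write $\mB=\mB_V'\oplus\mB_0'\oplus\mB_-'$ for the corresponding decomposition~\eqref{eqn:splitting}.

\begin{prop}
\label{prop:upper}
If $\lV J'-J\rV_{C^1}<\delta$, then $\dim W^{J'}+n(J',\varepsilon)\leq\kappa(X)$. If $J'$ also has a filling $X'$, then $n(J',\varepsilon)+\kappa(X')\leq\kappa(X)$.
\end{prop}

\begin{proof}
Let $E$ be the real span of the smooth kernel of $P_4'$ and the eigenfunctions with eigenvalues in $(0,\varepsilon)$. The kernel of $Dd_{J'}^c$ consists of the CR pluriharmonic functions of $J'$. Hence $\mB'=Dd_{J'}^cE$ has dimension $\dim W^{J'}+n(J',\varepsilon)$. For $u\in E$ and $\beta=Dd_{J'}^cu$,
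\begin{equation}
\label{eqn:small}
C_1\lV\delta_{J'}\beta\rV_2^2=C_1\lV P_4'u\rV_2^2\leq C_1\varepsilon\lp P_4'u,u\rp=\mL(\beta,\beta).
\end{equation}
If $\beta\perp\mB_0$, then~\eqref{eqn:estimate} and~\eqref{eqn:small} force $\beta=0$. Thus $\dim\mB'\leq\dim\mB_0=\kappa(X)$.

Suppose that $J'$ has a filling. Adding an element of $\mB_0'$ to $\beta$ leaves $\delta_{J'}\beta$ unchanged and does not decrease $\mL(\beta,\beta)$. So the same argument applies to $\mB'\oplus\mB_0'$.
\end{proof}

The lower bounds use the following form of the spectral theorem.

\begin{lem}
\label{lem:test}
Let $\tau>0$, and let $E$ be a finite-dimensional space of smooth real functions such that $\lV P_4'u\rV_2^2<\tau\lp P_4'u,u\rp$ for all nonzero $u\in E$. Then $n(J',\tau)\geq\dim E$.
\end{lem}

\begin{proof}
Otherwise some nonzero $u\in E$ is orthogonal to all eigenfunctions with eigenvalues in $(0,\tau)$. Its spectral measure is carried by the set where $\tau\lambda\leq\lambda^2$. Hence $\tau\lp P_4'u,u\rp\leq\lV P_4'u\rV_2^2$, a contradiction.
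\end{proof}

\begin{prop}
\label{prop:lower}
After decreasing $\delta$, the following holds. If $\lV J'-J\rV_{C^1}<\delta$ and $J'$ has a filling $X'$, then $n(J',\varepsilon)\geq\kappa(X)-\kappa(X')$.
\end{prop}

\begin{proof}
The elements of $\mB_0$ which are orthogonal to $\mB_0'$ form a space of dimension at least $\kappa(X)-\kappa(X')$. By Proposition~\ref{prop:splitting} for $J'$, each such element can be written as $\beta=Dd_{J'}^cu+\beta_-'$, where $\beta_-'\in\mB_-'$ and $u$ depends linearly on $\beta$. If $\beta\neq0$, then
\[ 4\lp P_4'u,u\rp=\mL(\beta,\beta)-\mL(\beta_-',\beta_-')\geq\mL(\beta,\beta)>0 . \]
On the other hand, $P_4'u=(\delta_{J'}-\delta_J)\beta$, and $\mB_0$ is a fixed finite-dimensional space of smooth forms. Therefore
\[ \lV P_4'u\rV_2^2\leq C\lV J'-J\rV_{C^1}^2\,\mL(\beta,\beta)\leq4C\delta^2\lp P_4'u,u\rp . \]
Choose $\delta$ so that $4C\delta^2<\varepsilon$ and apply Lemma~\ref{lem:test}.
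\end{proof}

To prove part (3), we show that finitely many given elements of $\mB$ are nearly of the form $Dd_{J'}^cu$ for a suitable small perturbation $J'$.

\begin{lem}
\label{lem:density}
Let $O\subset M$ be a nonempty open set. The forms $\sigma+\db_bv$, where $\sigma$ is a smooth $(0,1)$-form with compact support in $O$ and $v\in C^\infty(M;\bC)$, are $C^\infty$-dense among the $(0,1)$-forms on $M$.
\end{lem}

\begin{proof}
A continuous functional which annihilates these forms is given by a closed form $\omega=f\,\theta\wedge\theta^1$, with distributional coefficient, which vanishes on $O$. In local holomorphic coordinates of $X$, the form $\omega$ is a CR distribution times $dz^1\wedge dz^2$. CR distributions on a strictly pseudoconvex hypersurface are locally boundary values of holomorphic functions, so they have unique continuation~\cite{BER1999}. Since $M$ is connected, $\omega=0$. The Hahn--Banach theorem now gives the result.
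\end{proof}

\begin{prop}
\label{prop:perturb}
Let $\beta_1,\dotsc,\beta_m\in\mB$. There are compatible structures $J_k\to J$ and real functions $u_{j,k}$ such that $Dd_{J_k}^cu_{j,k}\to\beta_j$ for each $j$, with convergence in $C^\infty$.
\end{prop}

\begin{proof}
Fix distinct points $p_1,\dotsc,p_m\in M$. Using polynomials in the components of an embedding, choose CR functions $\psi_j$ with $\psi_j(p_j)=1$, $Z_1\psi_j(p_j)\neq0$, and $\psi_j(p_i)=-1$ for $i\neq j$. Choose disjoint neighborhoods $O_j$ of $p_j$ such that $\Real\psi_j>0$ and $Z_1\psi_j\neq0$ on $O_j$, while $\Real\psi_j<0$ on $O_i$ for $i\neq j$.

Write $\beta_j=D\alpha_j$. By Lemma~\ref{lem:density} and a diagonal argument, we may assume that $\alpha_j^{0,1}=\sigma_j+\db_bv_j$, where $\sigma_j$ has compact support in $O_j$. Define
\[ \phi_k=\sum_{i=1}^m\frac{\sigma_i(Z_{\bar1})}{Z_1e^{k\psi_i}},\qquad\overline Z^{(k)}=Z_{\bar1}+\phi_kZ_1 . \]
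The line spanned by $\overline Z^{(k)}$ does not depend on the local frame. Since $\Real\psi_i$ has a positive lower bound on the support of $\sigma_i$, we have $\phi_k\to0$ in $C^\infty$. For large $k$ this line is therefore the $(0,1)$-bundle of a compatible structure $J_k$, and $J_k\to J$.

Put $f_{j,k}=e^{k\psi_j}+v_j$. Then
\[ \overline Z^{(k)}f_{j,k}=\alpha_j(Z_{\bar1})+\phi_kZ_1v_j+\sum_{i\neq j}\sigma_i(Z_{\bar1})\frac{Z_1\psi_j}{Z_1\psi_i}\,e^{k(\psi_j-\psi_i)}, \]
and the last two terms tend to zero in $C^\infty$. The left side is the value on $\overline Z^{(k)}$ of the real form $d_b\Real f_{j,k}+d_{J_k}^c\Imaginary f_{j,k}$. This form therefore converges to $\alpha_j$ in $C^\infty$. Since $Dd_b=0$, we may take $u_{j,k}=\Imaginary f_{j,k}$.
\end{proof}

Parts (1) and (2) of Theorem~\ref{thm:spectrum} follow from Propositions~\ref{prop:upper} and~\ref{prop:lower}. For part (3), we may assume that $\kappa(X)>0$. Apply Proposition~\ref{prop:perturb} to an $\mL$-orthonormal basis $\{\beta_j\}$ of $\mB_0$, and let $P_4^k$ be the Paneitz operator of $J_k$. For $u=\sum_ja_ju_{j,k}$ with $\sum_ja_j^2=1$, equation~\eqref{eqn:delta} gives
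\[ 4\lp P_4^ku,u\rp\to1,\qquad P_4^ku=\delta_{J_k}Dd_{J_k}^cu\to\sum_ja_j\delta_J\beta_j=0, \]
uniformly in $(a_j)$. By Lemma~\ref{lem:test}, there are $\varepsilon_k\to0$ such that $n(J_k,\varepsilon_k)\geq\kappa(X)$ for large $k$. Equality holds by part (1). This completes the proof of Theorem~\ref{thm:spectrum}.

\section{The proof of Theorem~\ref{thm:curvature}}
\label{sec:curvature}

We identify $\sigma\in\mF$ with the real form $\sigma+\bar\sigma\in\Omega$. The idea is that $\mF$ is a complement of $\mV$ on which the linking form is given by a Bochner formula.

\begin{lem}
\label{lem:bochner}
We have $\Omega=\mV\oplus\mF$, and $\mL(\sigma,\sigma)=-2\,\mI(\sigma)$ for $\sigma\in\mF$.
\end{lem}

\begin{proof}
A form $\alpha\in\Omega$ lies in $\mV$ exactly when $\alpha^{0,1}$ is in the image of $\db_b$. It lies in $\mF$ exactly when $\db_b^\ast\alpha^{0,1}=0$. Since $(M,J)$ is embeddable, $\db_b^\ast\db_b$ has closed range and its partial inverse preserves smoothness~\cite{Kohn1986}, \cite[Theorem~25.20]{BealsGreiner1988}. This gives the decomposition.

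For $\sigma\in\mF$, the function $t$ of Lemma~\ref{lem:formulas} vanishes. Hence
\[ \mL(\sigma,\sigma)=-2\Imaginary\int_M\left(\sigma_{\bar1}\sigma_{1,0}+A_{11}\sigma_{\bar1}^2\right)dV . \]
By~\eqref{eqn:commute}, $i\sigma_{1,0}=\sigma_{1,1\bar1}-R\sigma_1$. Multiplying by $\sigma_{\bar1}$ and integrating by parts gives
\[ \Imaginary\int_M\sigma_{\bar1}\sigma_{1,0}\,dV=\int_M\left(\lv\sigma_{1,1}\rv^2+R\lv\sigma_1\rv^2\right)dV . \qedhere \]
\end{proof}

\begin{prop}
\label{prop:count}
We have $g(X)\leq N(\theta)$, with equality if $\theta$ is torsion-free.
\end{prop}

\begin{proof}
Since $\mU\supset\mV$ and $\Omega=\mV\oplus\mF$, the space $\mU\cap\mF$ is isomorphic to $\mU/\mV$. So it has dimension $g(X)$. On this space $\mL\geq0$, and hence $\mI\leq0$.

If the torsion vanishes, then $\nabla_T$ commutes with $\nabla_{\bar1}$~\cite[Lemma~2.3]{Lee1988}. For $\sigma\in\mF$, the coefficient $\gamma_1=\sigma_{1,0}$ in~\eqref{eqn:D} then satisfies $\gamma_{1,\bar1}=0$. Thus $\mF\perp\mV$. If $\mI\leq0$ on a subspace $\mF'\subset\mF$, it follows that $\mL\geq0$ on $\mV\oplus\mF'$. Theorem~\ref{thm:index}(4) gives $\dim\mF'\leq g(X)$.
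\end{proof}

To estimate $N(\theta)$, we adapt the argument of Li and Yau~\cite{LiYau1983} to $(1,0)$-forms. Let $q$ and $S$ be as in~\eqref{eqn:sobolev}. For an arbitrary $(1,0)$-form $\sigma$, set
\[ E(\sigma)=\int_M\left(\lv\sigma_{1,1}\rv^2+\lv\sigma_{1,\bar1}\rv^2+q\lv\sigma_1\rv^2\right)dV . \]
Kato's inequality and~\eqref{eqn:sobolev} give $S\lV\sigma_1\rV_4^2\leq E(\sigma)$. Let $w$ be a smooth positive function, and let $H$ be the self-adjoint operator on $L^2(w\,dV)$ with quadratic form $E$. It is subelliptic, with discrete spectrum $0<\lambda_1\leq\lambda_2\leq\dotsb$, where multiplicities are counted over $\bC$.

\begin{lem}
\label{lem:clr}
The number of $j$ with $\lambda_j<1$ is at most $e^2S^{-2}\lV w\rV_2^2$.
\end{lem}

\begin{proof}
Let $H_0$ be the operator on functions in $L^2(w\,dV)$ whose quadratic form is the right side of~\eqref{eqn:sobolev}. It is nonnegative. Let $k_t(x,y)$ be the kernel of $e^{-tH}$ with respect to $w\,dV$. By Kato's inequality, $\lv k_t\rv$ is bounded pointwise by the kernel of $e^{-tH_0}$~\cite{HSU1977}. Hence the function
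\[ \Phi_t(x)=\int_M\lv k_t(x,y)\rv\,w(y)^{3/2}\,dV_y \]
satisfies $\Phi_t\leq e^{-tH_0}w^{1/2}$. It follows that $\int_M\Phi_t^2\,w\,dV\leq\lV w\rV_2^2$.

Put
\[ \Theta(t)=\sum_je^{-2\lambda_jt}=\iint\lv k_t(x,y)\rv^2\,w(x)w(y)\,dV_x\,dV_y . \]
The eigenfunction expansion of $k_t$ gives
\[ -\Theta'(t)=2\int_ME\bigl(k_t(\cdot,x)\bigr)\,w(x)\,dV_x\geq2S\int_M\lV k_t(\cdot,x)\rV_4^2\,w(x)\,dV_x . \]
Write $\lv k_t\rv^2w(y)=\lv k_t\rv^{4/3}\bigl(\lv k_t\rv w(y)^{3/2}\bigr)^{2/3}$. Applying H\"older's inequality in $y$ and then in $x$, we obtain
\[ \Theta\leq\int_M\lV k_t(\cdot,x)\rV_4^{4/3}\,\Phi_t(x)^{2/3}\,w(x)\,dV_x\leq\left(\frac{-\Theta'}{2S}\right)^{2/3}\lV w\rV_2^{2/3}. \]
Thus $(\Theta^{-1/2})'\geq S/\lV w\rV_2$, and so $\Theta(1)\leq S^{-2}\lV w\rV_2^2$. Each $\lambda_j<1$ contributes at least $e^{-2}$ to $\Theta(1)$.
\end{proof}

Choose a smooth function $w>(q+\lv A\rv-R)_+$. If $\sigma\in\mF$ is nonzero and $\mI(\sigma)\leq0$, then
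\[ E(\sigma)\leq\int_M\left(q+\lv A\rv-R\right)\lv\sigma_1\rv^2\,dV<\int_Mw\lv\sigma_1\rv^2\,dV . \]
Such a form has a nonzero projection onto the eigenspaces of $H$ with $\lambda_j<1$. Counting real dimensions, we conclude from Proposition~\ref{prop:count} and Lemma~\ref{lem:clr} that
\[ g(X)\leq N(\theta)\leq2e^2S^{-2}\lV w\rV_2^2 . \]
Letting $w$ tend uniformly to $(q+\lv A\rv-R)_+$ proves~\eqref{eqn:main_bound}. The choice $q=R/4$ and $S=Y[J]/4$ gives~\eqref{eqn:yamabe_bound}. This completes the proof of Theorem~\ref{thm:curvature}.

\begin{remark}
\label{rem:sharp}
Proposition~\ref{prop:count} shows that $g(X)=0$ whenever $R>\lv A\rv$. This condition cannot be relaxed to $R\geq\lv A\rv$. Indeed, the boundary of the tube $\{\lv\Imaginary z\rv\leq1\}\subset\bC^2/\bZ^2$ has a contact form with $R=\lv A\rv=1/2$, and the tube has $b_2^0=1$.

Next, take the unit disc bundle of a negatively curved Hermitian line bundle over a curve of genus two. Let $X_k$ be its pullback to a connected unbranched $k$-fold cover of the curve. A partition of unity shows that~\eqref{eqn:sobolev} holds on $\partial X_k$, for the lifted contact form, with $q=1$ and $S$ independent of $k$. The right side of~\eqref{eqn:main_bound} is then proportional to $k$, while $g(X_k)\geq2h^{0,1}(X_k)\geq2(k+1)$.
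\end{remark}

\section{The proof of Corollary~\ref{cor:applications}}
\label{sec:cor}

By Theorem~\ref{thm:curvature}, $g(X)\leq\mE[J]$. We treat the three parts in turn.

For part (1), let $\theta_0$ be a contact form of zero CR $Q$-curvature, which exists by~\cite[Theorem~1.5]{Takeuchi2020}. For $\theta=e^u\theta_0$, the transformation law of Case and Yang~\cite{CaseYang2013} reads
\[ \int_M\left(R^2-4\lv A\rv^2\right)dV=\overline{Q}{}^\prime[J]+12\lp P_4u,u\rp\geq\overline{Q}{}^\prime[J], \]
where $\lp P_4u,u\rp$ is computed with $\theta_0$. By~\cite[Theorem~1.4]{Takeuchi2020}, we may choose $\theta$ with unit volume and $R=Y[J]$. Then $4\int_M\lv A\rv^2\,dV\leq Y[J]^2-\overline{Q}{}^\prime[J]$. Since $R>0$, part (1) follows from~\eqref{eqn:yamabe_bound}.

For part (2), let $X'$ be a filling of $(M,J')$. Epstein's formula~\cite{Epstein2008,Epstein2012} is
\[ \RInd(J,J')=h^{0,1}(X)-h^{0,1}(X')+\frac{(\chi+\sign)(X)-(\chi+\sign)(X')}4 . \]
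By fact (a) of Section~\ref{sec:index}, $b_3(X)=0$ and the map $H^1(X;\bR)\to H^1(M;\bR)$ is injective. Its cokernel is the radical of the intersection form, so $b_2^0(X)=b_1(M)-b_1(X)$. Therefore
\[ (\chi+\sign)(X)=1-b_1(M)+2b_2^+(X)+2b_2^0(X), \]
and likewise for $X'$. Hence $\RInd(J,J')=\frac12\left(g(X)-g(X')\right)$. Part (2) follows because $0\leq g(X)\leq\mE[J]$ and $0\leq g(X')\leq\mE[J']$.

For part (3), we use a theorem of Stipsicz~\cite{Stipsicz2003}: there is a constant $K$, depending only on $(M,\xi)$, such that every Stein filling satisfies $2\chi+3\sign\geq K$. This inequality says that
\[ b_2^-(X)\leq5b_2^+(X)+2b_2^0(X)-2b_1(X)+2-K . \]
Thus $b_1(X)+b_2(X)\leq6g(X)+2-K\leq6\,\mE[J]+2-K$.

\begin{thebibliography}{99}

\bibitem{BER1999} M.~S. Baouendi, P.~Ebenfelt and L.~P. Rothschild, \emph{Real submanifolds in complex space and their mappings}, Princeton University Press, 1999.

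\bibitem{BaykurVanHornMorris2015} R.~\.I. Baykur and J.~Van Horn-Morris, Families of contact 3-manifolds with arbitrarily large Stein fillings, \emph{J. Differential Geom.} 101 (2015).

\bibitem{BealsGreiner1988} R.~Beals and P.~Greiner, \emph{Calculus on Heisenberg manifolds}, Ann. of Math. Stud. 119, Princeton University Press, 1988.

\bibitem{BogomolovDeOliveira1997} F.~A. Bogomolov and B.~de~Oliveira, Stein small deformations of strictly pseudoconvex surfaces, \emph{Contemp. Math.} 207 (1997).

\bibitem{CaseChanilloYang2015} J.~S. Case, S.~Chanillo and P.~Yang, A remark on the kernel of the CR Paneitz operator, \emph{Nonlinear Anal.} 126 (2015).

\bibitem{CaseChanilloYang2016} J.~S. Case, S.~Chanillo and P.~Yang, The CR Paneitz operator and the stability of CR pluriharmonic functions, \emph{Adv. Math.} 287 (2016).

\bibitem{CaseYang2013} J.~S. Case and P.~Yang, A Paneitz-type operator for CR pluriharmonic functions, \emph{Bull. Inst. Math. Acad. Sin. (N.S.)} 8 (2013).

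\bibitem{ChanilloChiuYang2012} S.~Chanillo, H.-L. Chiu and P.~Yang, Embeddability for 3-dimensional Cauchy--Riemann manifolds and CR Yamabe invariants, \emph{Duke Math. J.} 161 (2012).

\bibitem{Epstein1998} C.~L. Epstein, A relative index on the space of embeddable CR-structures, I, II, \emph{Ann. of Math.} 147 (1998).

\bibitem{Epstein2008} C.~L. Epstein, Subelliptic $\mathrm{Spin}_{\bC}$ Dirac operators, III: The Atiyah--Weinstein conjecture, \emph{Ann. of Math.} 168 (2008).

\bibitem{Epstein2012} C.~L. Epstein, Subelliptic $\mathrm{Spin}_{\bC}$ Dirac operators, IV: Proof of the relative index conjecture, arXiv:1203.5456.

\bibitem{FollandKohn1972} G.~B. Folland and J.~J. Kohn, \emph{The Neumann problem for the Cauchy--Riemann complex}, Ann. of Math. Stud. 75, Princeton University Press, 1972.

\bibitem{FrankLiebSeiringer2010} R.~L. Frank, E.~H. Lieb and R.~Seiringer, Equivalence of Sobolev inequalities and Lieb--Thirring inequalities, in \emph{XVIth International Congress on Mathematical Physics}, World Scientific, 2010.

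\bibitem{GrahamLee1988} C.~R. Graham and J.~M. Lee, Smooth solutions of degenerate Laplacians on strictly pseudoconvex domains, \emph{Duke Math. J.} 57 (1988).

\bibitem{HSU1977} H.~Hess, R.~Schrader and D.~A. Uhlenbrock, Domination of semigroups and generalization of Kato's inequality, \emph{Duke Math. J.} 44 (1977).

\bibitem{HoTakeuchi2026} P.~T. Ho and Y.~Takeuchi, Non-embeddable torus and CR Paneitz operator, arXiv:2606.24508.

\bibitem{Hsiao2015} C.-Y. Hsiao, On CR Paneitz operators and CR pluriharmonic functions, \emph{Math. Ann.} 362 (2015).

\bibitem{Kohn1986} J.~J. Kohn, The range of the tangential Cauchy--Riemann operator, \emph{Duke Math. J.} 53 (1986).

\bibitem{KohnRossi1965} J.~J. Kohn and H.~Rossi, On the extension of holomorphic functions from the boundary of a complex manifold, \emph{Ann. of Math.} 81 (1965).

\bibitem{Lee1988} J.~M. Lee, Pseudo-Einstein structures on CR manifolds, \emph{Amer. J. Math.} 110 (1988).

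\bibitem{Lempert1995} L.~Lempert, Algebraic approximations in analytic geometry, \emph{Invent. Math.} 121 (1995).

\bibitem{LiYau1983} P.~Li and S.-T. Yau, On the Schr\"odinger equation and the eigenvalue problem, \emph{Comm. Math. Phys.} 88 (1983).

\bibitem{Ponge2008} R.~Ponge, Heisenberg calculus and spectral theory of hypoelliptic operators on Heisenberg manifolds, \emph{Mem. Amer. Math. Soc.} 194 (2008).

\bibitem{Rumin1994} M.~Rumin, Formes diff\'erentielles sur les vari\'et\'es de contact, \emph{J. Differential Geom.} 39 (1994).

\bibitem{Siu1969} Y.-T. Siu, Analytic sheaf cohomology groups of dimension $n$ of $n$-dimensional noncompact complex manifolds, \emph{Pacific J. Math.} 28 (1969).

\bibitem{Stipsicz2003} A.~I. Stipsicz, On the geography of Stein fillings of certain 3-manifolds, \emph{Michigan Math. J.} 51 (2003).

\bibitem{Takeuchi2020} Y.~Takeuchi, Nonnegativity of the CR Paneitz operator for embeddable CR manifolds, \emph{Duke Math. J.} 169 (2020).

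\bibitem{Takeuchi2023} Y.~Takeuchi, Analysis of the critical CR GJMS operator, \emph{Amer. J. Math.} 145 (2023).

\bibitem{Takeuchi2024} Y.~Takeuchi, CR Paneitz operator on non-embeddable CR manifolds, arXiv:2407.16185.

\end{thebibliography}
\end{document}
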